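# CLIQUE MINORS IN HIGHLY CONNECTED GRAPHS OF LARGE TREE-WIDTH

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We prove that for every integer t ≥ 5 there is an integer w such that every t-connected graph of tree-width at least w either has a K_t minor, or has t−5 vertices whose deletion leaves a planar graph. This was known for t ≤ 7. It is the large tree-width case of a theorem announced by Norin and Thomas, for which no proof has been published.

## 1. INTRODUCTION

All graphs are finite and simple. A graph is *k-apex* if it can be made planar by deleting at most k vertices. A (t−5)-apex graph has no K_t minor. By joining t−5 new vertices to a 5-connected planar graph one obtains t-connected examples of arbitrarily large tree-width. Our subject is the converse, whose first case is due to Wagner [17].

**(1.1)** *Every 4-connected graph with no K_5 minor is planar.*

Ding, Oporowski, Thomas and Vertigan [4] determined how non-planarity shows itself in a large 4-connected graph. Jørgensen [7] conjectured that every 6-connected graph with no K_6 minor is 1-apex. For large graphs this was proved by Kawarabayashi, Norin, Thomas and Wollan [8, 9], and the next case was recently proved by Erginsoy [5].

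**(1.2)** *For t = 6, 7, every sufficiently large t-connected graph with no K_t minor is (t−5)-apex.*

Around 2010 Norin and Thomas announced that the same holds for every t, but no proof has appeared (see [5, 9]). Both proofs of (1.2) treat bounded and large tree-width separately. We settle the large tree-width case for every t.

**(1.3)** *For every integer t ≥ 5 there is an integer w such that every t-connected graph of tree-width at least w with no K_t minor is (t−5)-apex.*

By the Four Color Theorem and Euler's formula this has the following corollary.

**(1.4)** *For t and w as in (1.3), every t-connected graph of tree-width at least w with no K_t minor is (t−1)-colorable and has a vertex of degree t.*

We do not prove the bounded tree-width case of the announced theorem. Our proof does not use (1.2), and so for t = 6 it gives another proof of the large tree-width theorem of [9].

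Several ideas come from earlier work. Applying Euler's formula to the excluded minor structure theorem is the method of [1], and is also used in [5]. Bridge graphs and moving tokens along a linear decomposition appear in [6, 8]. Finishing with a pinwheel is from [5, 12], and the fact that two separated crosses yield K_6 is used in [9].

The main new steps are an exact count for a vortex, in Section 5, and the treatment of the case where Euler's formula is tight, in Section 7. Section 2 lists results from other papers. In Sections 3 and 4 we choose a minimal counterexample and exclude three configurations. Section 6 shows that the counterexample is nearly a 6-regular triangulation with some vertices added.

## 2. RESULTS FROM OTHER PAPERS

A *society* is a graph with a cyclically ordered set Ω of vertices. It is *rural* if it can be drawn in a disk with Ω on the boundary in order. A *cross* is a pair of disjoint paths whose ends, called its *feet*, alternate in Ω, and which are otherwise disjoint from Ω. The following is in [14].

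**(2.1)** *If a society has no cross, then it has disjoint, pairwise non-adjacent vertex sets, each avoiding Ω and having at most three neighbors, such that deleting each set and making its neighbors pairwise adjacent yields a rural society.*

Let S be a subdivision of a 3-connected plane graph; the subdivided edges are its *segments*. An *S-path* meets S exactly in its ends. A *jump* is an S-path whose ends lie on no common face. A *free cross* is a pair of disjoint S-paths whose ends alternate on a face boundary, such that neither path has both ends in one segment, and the four ends do not lie in two adjacent segments. A 3-connected graph is *almost 4-connected* if every separation of order three has a side with at most four vertices. The next result is a special case of [4, (2.1)]; see also [12].

**(2.2)** *Let F be an almost 4-connected triangle-free planar graph on at least seven vertices, and let H be a 4-connected non-planar graph containing a subdivision of F. Then H contains a subdivision of F that has a jump or a free cross, and in which the vertices of degree at least four are represented as before.*

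A *k-pinwheel with n vanes* is obtained from a circular ladder with 2n rungs by subdividing every second rung, and adding k vertices adjacent to all the subdividing vertices. Starting from a Möbius ladder gives a *Möbius k-pinwheel*. We need a weak form of [12, (10.2)].

**(2.3)** *For all k, n ≥ 1 there is N such that every (k+5)-connected graph containing a subdivision of a k-pinwheel with N vanes is k-apex or has a Möbius k-pinwheel with n vanes as a minor.*

Given a tangle, a set Z is *free* if no separation of order less than |Z| has Z in its small side. The following is proved in [11].

**(2.4)** *For all k ≤ g there is h such that if Z is a free set of k vertices for a tangle of order at least h, then the graph has a g×g grid minor in which the vertices of Z lie in distinct branch sets of the first row.*

Finally we need the structure theorem in the form of [3, Theorem 2].

**(2.5)** *For every t ≥ 5 there is α, and for every β ≥ 3 there is α_0, such that the following holds for every r ≥ β. Every graph G with no K_t minor and sufficiently large tree-width has a set Y of at most α_0 vertices such that G−Y is the edge-disjoint union of a graph G_0, at most α disjoint* vortices, *and some* cells. *The graph G_0 is drawn in a surface Σ in which K_t cannot be drawn. A vortex or cell meets the other pieces only in its* society, *which lies in G_0, in order on the boundary of a disk. The interiors of these disks are disjoint from G_0 and from each other. Moreover:*

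*(i) A cell has at most three society vertices. Any one or two pairs of them can be joined by internally disjoint paths of the cell with no interior vertex in the society. Let G_0′ be obtained from G_0 by joining all such pairs.*

*(ii) G_0′ contains an r-wall, and has representativity at least β unless Σ is the sphere.*

*(iii) The society of each vortex is enclosed by β concentric cycles of G_0′, and β disjoint paths from the society meet each of these cycles in a subpath. The closed disks bounded by the outermost cycles are disjoint from each other and from the wall.*

*(iv) A vortex with society x_1,…,x_n has a path-decomposition X_1,…,X_n, where X_s meets the society in {x_{s−1}, x_s} (with x_0 = x_1). The* cuts *X_s ∩ X_{s+1} all have the same size, at most α, and each contains exactly one society vertex, namely x_s. They are linked by that many disjoint paths. One of these, P, visits the society in order, meets G_0 nowhere else, and may use cells. The others lie in the vortex.*

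## 3. A MINIMAL COUNTEREXAMPLE

By (1.1) we may fix t ≥ 6. Suppose that (1.3) fails. By the grid theorem [13], for every n some t-connected graph with no K_t minor is not (t−5)-apex and has an n×n grid minor. Let G_n be such a graph with the fewest vertices.

We study the whole sequence at once, and write G for G_n with n large. A quantity is *bounded* if it is bounded independently of n, and *many* means a number tending to infinity with n. We pass to subsequences without comment, so that each quantity considered is of one kind or the other. A *constant* depends only on t.

**(3.1)** *For every θ there is q(θ), depending only on t and θ, such that every separation of G of order at most θ has a side with at most q(θ) vertices.*

*Proof.* One side X of the separation meets at most θ²+θ branch sets of the grid minor. So whether the grid survives a replacement of G[X] depends only on the minors of G[X] of bounded size, rooted at the separator. Being t-connected, having a K_t minor and being (t−5)-apex are expressible in monadic second-order logic.

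Hence the graphs with at most θ labeled vertices fall into finitely many classes such that a replacement within a class preserves all four properties [2]. By minimality G[X] is a smallest member of its class. □

Thus for every bounded set Y the graph G−Y has one *large* component, and the others have bounded total size. The separations of G−Y of order below any fixed bound, oriented away from their bounded sides, form a tangle.

For A ⊆ V(G), an *A-mark* is a connected subgraph of G−A in which every vertex of A has a neighbor. We shall find K_t minors as follows. Suppose G−A has a K_{t−|A|} minor in which every branch set contains an A-mark, and there are |A|−1 further disjoint A-marks outside the branch sets, called *spare*. Merging the spare marks with distinct vertices of A gives a K_t minor.

**(3.2)** *Let Y be bounded, and let many disjoint bounded connected sets in G−Y be given. Then there are a set H of at most t−2 vertices and many of the given sets W, with sets T_W ⊆ D_W, such that the following hold in G′ = G−Y−H.*

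*(i) The sets W extend to disjoint bounded H-marks.*

*(ii) D_W is bounded and connected and contains W, and the distances between the sets D_W tend to infinity.*

*(iii) 1 ≤ |T_W| ≤ |W|, the set D_W−T_W has no neighbor outside D_W, and every vertex of T_W has a neighbor in the large component of G′−D_W.*

*(iv) For any fixed number of the sets W, deleting their sets D_W−T_W leaves a grid minor of any fixed size, with the vertices of their sets T_W in distinct branch sets of the first row.*

*Proof.* Choose H as large as possible so that many of the sets satisfy (i). Then |H| ≤ t−2, since K_{t−1,t} has a K_t minor.

For every ρ, many of the H-marks are at pairwise distance more than ρ in G′. Otherwise many lie within distance ρ of one of them. Then some vertex z is joined to many marks by paths of bounded length, disjoint except for z. After passing to a subfamily we could add z to H. So we may assume that the distances tend to infinity, and that every W is in the large component of G′.

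Take a separation of G′ of minimum order with W in its bounded side D_W, and subject to that with D_W minimal. Let T_W be its separator. Then (ii) and (iii) hold.

For (iv), by (2.4) it suffices to show that the union of the chosen sets T_W is free. If not, some separation of G′ of order less than Σ|T_W| has all the chosen sets D_W in its bounded side. By (ii) each component of that side contains at most one of them. So that component contains at least |T_W| vertices of the separator, a contradiction. □

**(3.3)** *Let Y be bounded. Then G−Y does not contain many disjoint bounded connected sets, each with at least t−3 neighbors in Y.*

*Proof.* We may assume that the sets are A-marks for one set A of size t−3. Apply (3.2)(iv) to t of them. Three of the sets D_W can be extended through the grid to the branch sets of a K_3 minor, and the others are spare. □

Together with (3.1), this implies that in (3.2) we may assume |D_W| ≤ q(|W|+t), whatever the size of Y.

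## 4. COMMON NEIGHBORS

**(4.1)** *No t−4 vertices of G have many common neighbors.*

*Proof.* Suppose that the set A does, and let G′ = G−A. Then G′ is 4-connected. Apply (3.2) with Y = A to the common neighbors. By (3.3) the set H is empty. So we can choose a large fixed number of common neighbors, which we call *marks*, whose distances in G′ tend to infinity. Let G* be obtained from G′ by adding a vertex z* adjacent to the marks. We shall find a K_4 minor of G′ whose branch sets are A-marks, with t−5 spare marks.

Suppose first that G* is planar. Then the marks lie on a face f of G′. Every z ∈ A has a neighbor y_z of G′ not on f, for otherwise G is (t−5)-apex. By 4-connectivity y_z shares a face with at most one mark. Choose a set M of t−5 marks that share a face with no y_z.

The graph G′−M is 3-connected, for otherwise by (3.1) a bounded connected set would be adjacent to two members of M. Its face containing f is therefore bounded by an induced non-separating cycle. This cycle contains the remaining marks and no y_z. Three arcs of it and the rest of G′−M are the required branch sets.

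So G* is non-planar. Let F consist of a *top rail* u_1…u_{2n}u_1, a *bottom rail* v_1…v_nv_1, *rungs* u_{2i−1}v_i and *spokes* z*u_{2i}, where n is large. Then F is almost 4-connected and triangle-free, and by (3.2)(iv) G* contains a subdivision of F centered at z*. By (2.2) we may assume that it has a jump or a free cross. Every path leaving z* starts with a mark.

The ends of the jump or cross divide the subdivision into at most four sectors. Fix a long *clean part* within the longest sector, and read the rest of the rails from left to right.

(1) *One of the following holds.*

*(a) Outside the clean part there are two disjoint paths of G′ joining its ends crosswise: top left to bottom right, and bottom left to top right.*

*(b) The top rail can be rerouted outside the clean part so that a mark outside the clean part is joined to the bottom rail by a path of G′ avoiding the new top rail.*

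Consider a jump. Say that a point is *above* if it lies on a spoke but not on the top rail, and *below* if it lies on a rung or the bottom rail but not on the top rail. If one end is above and the other below, then (b) holds.

If neither end is below, reroute the top rail along the jump and parts of spokes. As the ends share no face, this frees the end of a spoke and the end of a rung, and (b) holds. Otherwise slide the ends along rungs until one is on each rail. A rung lies strictly between them, and this rung and the jump give (a).

Next consider a free cross on the face bounded by the bottom rail, with feet f_1,…,f_4 in order. By freeness there are rungs ending at r and r′, where r precedes r′, r is strictly between f_1 and f_3, and r′ is strictly between f_2 and f_4. The path f_1f_3 followed by the rung at r′, and the rung at r followed by the path f_2f_4, give (a).

On any other face, freeness allows us to slide the feet along the boundary to four distinct branch vertices. On a face at z* this gives (b). On a pentagon it gives (a) if the unused corner is on the top rail, and (b) otherwise. This proves (1).

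In case (a), divide the top rail of the clean part into consecutive paths B_1,…,B_4, each with a mark attached. Extend B_1 along its crosswise path and then along the bottom rail, until rungs join it to B_4 and B_3. Extend B_4 similarly until a rung joins it to B_2. Between B_2 and B_3 the bottom rail is unused. Diverting their connection along it frees t−5 spare marks.

In case (b), divert the top rail along a section of the bottom rail in the clean part, again freeing spare marks. Three arcs of the resulting cycle with marks attached, and the rest of the bottom rail with its mark, are the required branch sets. □

**(4.2)** *There is a constant N with the following property. If |A| = t−5, then G−A contains no subdivision of a circular or Möbius ladder in which N rungs have an interior vertex adjacent to all of A.*

*Proof.* By (2.3), and since G is not (t−5)-apex, it suffices to show that a large Möbius (t−5)-pinwheel has a K_t minor. Divide its rim into five nearly equal arcs. Every two of them are consecutive or joined by a rung. Give each arc the subdividing vertex of one rung, and use other such vertices as spare marks. □

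**(4.3)** *In (3.2), it is impossible that many of the graphs G[D_W] can be drawn in a disk with T_W on the boundary, with a vertex u_W that is not on the outer face and has t−5 neighbors in Y.*

*Proof.* We may assume that these t−5 neighbors always form the same set A. We may also assume that D_W contains four paths from u_W to T_W, disjoint except for u_W. Otherwise three vertices would cut off a bounded connected set with t−3 neighbors in Y∪H, and (3.3) applies. Call the ends of these paths *terminals*.

The paths divide the disk into four sectors. In each sector, the boundary of the union of the faces at u_W contains a path joining the two bounding paths. Use two opposite sectors. Then for every partition of the terminals into two pairs there are two disjoint paths from one pair to the other, joined by a rung through u_W.

Take a large fixed number of the sets, and a grid as in (3.2)(iv). Number the terminals of each set from left to right in the first row. By Ramsey's theorem we may assume that the order of terminal a of the i-th set and terminal b of the j-th set, for i < j, depends only on a and b. Then the terminals fill at most four intervals of the row. In each interval the sets follow one another in increasing or decreasing order, each contributing a block of consecutive terminals.

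Join two terminals of the first set to two of the second, by nested arcs between neighboring blocks. Join the other two terminals of the second set to the third set in the same way, and so on. Finally, join the two unused terminals of the first set to those of the last by disjoint paths in lower rows. The result is a circular or Möbius ladder, contrary to (4.2). □

## 5. VORTICES

From now on we fix the structure (2.5), where β is a sufficiently large constant and r tends to infinity. By (3.1) and (3.3), the cells that have vertices outside G_0 have bounded total size. Call their vertices *exceptional*. Every edge of G_0′ with a non-exceptional end is an edge of G.

For a society vertex x of a vortex, let out(x) be the number of its neighbors in G_0′ other than its predecessor and successor in the society. Let κ(x) = out(x)−2. Our aim is to show that κ cannot be very negative on an interval.

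We need a consequence of Menger's theorem. Let K be a graph with sets L, R of size w. A *linkage* is a set of w disjoint L–R paths; suppose that one exists. A *minimum separation* is a separation (X_1, X_2) of order w with L ⊆ X_1 and R ⊆ X_2. For v ∉ L∪R, the *window* S(v) consists of the vertices that lie in X_1−X_2 whenever v does, and in X_2−X_1 whenever v does.

**(5.1)** *The window S(v) has at most 2w neighbors. If some linkage misses v, then no vertex of S(v) belongs to every linkage. If v precedes v′ on a path of a linkage, y ∈ S(v) and y′ ∈ S(v′), then after attaching new vertices e to y and e′ to y′ there are w+1 disjoint paths from L∪{e′} to R∪{e}.*

*Proof.* By submodularity there is a last minimum separation with v strictly on its right, and a first with v strictly on its left. The window consists of the vertices strictly between these two, which proves the first statement.

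If a linkage misses v, then v is in no minimum separator, and hence neither is any vertex of S(v). This proves the second statement.

If the third fails, then a minimum separation has y′ ∈ X_1 and y ∈ X_2. Then v′ ∈ X_1 and v ∈ X_2, which is impossible. □

Fix a vortex with society Ω. Choose many of its cuts, with no exceptional society vertex between the first and the last. The *tile* between two of them consists of the part of the vortex between them, together with the edges of G joining consecutive society vertices there.

By Ramsey's theorem we may assume that any two chosen cuts meet in the same set Z_0. Delete Z_0 from the tiles. Index the remaining paths of (2.5)(iv), and the vertices of each cut, so that P has index 0.

A linkage of a tile defines a permutation π of the indices. It also defines a *bridge graph* F, in which i and j are adjacent if the paths starting at i and j are joined by a path internally disjoint from the linkage. The *type* of the tile records all pairs (π, F) that occur, and also the neighbors in Y∪Z_0 of the component containing P.

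By Ramsey's theorem again, we may assume that the tiles between any two chosen cuts all have the same type. We then call the chosen cuts a *homogeneous stretch*. Concatenating linkages shows three things:

- the permutations form a group Γ;
- the union B of the bridge graphs is invariant under Γ;
- every edge of B occurs in a linkage with the identity permutation.

Discard the components of the tiles that do not contain P. Now B is a connected graph on an index set I. Let Z be the set of vertices of Y∪Z_0 with a neighbor in the tiles.

If Γ moves 0, put μ = |I|. Otherwise number the indices so that 0,1,…,ℓ is a longest path of B in which 0,…,ℓ−1 have no other neighbors. These indices, including ℓ, are fixed by Γ. Let J = I−{0,…,ℓ−1} and w = |J|. If w = 1 we call the stretch *planar*. If w > 1, then ℓ has two neighbors in J, and we put μ = w−1. Thus μ ≥ 2 for every non-planar stretch.

**(5.2)** *Let a constant number of sufficiently long disjoint intervals of Ω be given, and a set X_0 of constant size. Then G_0′−Ω−X_0 has a grid minor of any prescribed constant size, in which distinct branch sets of the first row are adjacent to the given intervals.*

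*Proof.* Let X be a set of fewer than β vertices outside Ω. The concentric cycles missed by X lie in one component L(X) of G_0′−Ω−X, because X misses one of the β paths. These components define a tangle of order ⌊β/3⌋.

The society vertices with a neighbor in L(X) divide Ω into intervals. Since L(X) contains a cycle enclosing Ω, planarity implies that each of these intervals is separated from the wall by X, Y and at most two cuts. By (3.1) they have bounded length. So every sufficiently long interval has a neighbor in L(X).

Now choose a neighbor of each given interval in turn, keeping the chosen set free in G_0′−Ω−X_0. If no neighbor of the next interval could be added, then by submodularity one separation of constant order would have all of them in its small side. This contradicts the previous paragraph. Apply (2.4). □

By the Erdős–Szekeres theorem we may assume that the intervals attach to the first row in order. We shall only use a subdivided wall within the grid. It has no triangles, so by (2.5)(i) its edges can be realized in G. The rows of the grid now behave as further paths running beside the stretch. They extend B by a path attached at 0, which we call the *tail*.

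**(5.3)** *Consider a homogeneous stretch. Let A consist of Z and possibly some vertices of Y. Suppose that for the latter there are disjoint paths of constant length in G_0′−Ω, one for each tile, each adjacent to that tile and to all of these vertices. Then |A| ≤ t−4, and if the stretch is not planar, then |A| ≤ t−2μ−3.*

*Proof.* Choose the tail by (5.2) so as to avoid a sufficiently large constant number of the given paths. We build branch sets from left to right, thinking of each as a token that occupies a vertex of B or of the tail.

Using one tile, a token can move to an adjacent free vertex, or all tokens in B can be permuted by an element of Γ. We leave an idle tile between any two actions. The tokens in the tail form a stack, whose *first* token is the one nearest to B.

When B is empty, the first token can enter it, take a whole tile and its given path, and come back. It then contains an A-mark, and we say that it has been *marked*. Spare marks are made in the same way.

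Consecutive tokens of the stack can be made adjacent; we say that they *meet*. A token can end, a new first token can start, and a token can be *replaced* by a new one that meets it. Finally, the stack at the right end can be joined to the stack at the left end, in the same order, by nested paths in lower rows.

Mark a token, replace it by a second and mark that, replace it by a third and mark that, and make the third meet the first through the lower rows. This gives K_3, and so |A| ≤ t−4. Assume now that the stretch is not planar.

(1) *The first μ tokens of the stack can be permuted arbitrarily.*

By induction it suffices, for 2 ≤ s ≤ μ, to find a permutation of the first s tokens that moves the s-th. Tokens can fill any set of vertices of B in order of decreasing distance from 0, and can leave in order of increasing distance.

If π ∈ Γ moves 0, fill s vertices including 0 and π^{−1}(0), apply π, and let the tokens leave. Otherwise fill s vertices of J−{ℓ}, the last two being neighbors of ℓ, and let the second-last token leave first. This proves (1).

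So in a stack of at most μ+1 tokens every two can meet, and the first μ can be marked. We do this after every step below, and so produce K_{2μ+2} with branch sets a_1,…,a_μ, b_1,…,b_{μ+2}.

Begin with a_1,…,a_μ. Start b_1, keeping a_μ last. Replace a_i by b_{i+1} for i = 1,…,μ in turn, and then replace b_1 by b_{μ+2}. Now the a's have met each other, the b's have met each other, and a_i has met b_j for all j ≤ i+1. Only b_{μ+1} is unmarked.

End b_2. The stack has μ tokens, so b_{μ+1} can be marked. Start a_1′, keeping b_{μ+2} last, and replace b_{i+1} by a_i′ for i = 2,…,μ in turn. Then a_i′ has met b_j for all j ≥ i+2. End b_{μ+2}, put the a_i′ in the initial order, and join each a_i′ to a_i.

Hence 2μ+2+|A| ≤ t−1. □

If Γ fixes 0, then in every linkage the society vertices lie on the path of index 0. Given a linkage (P_i) of a tile, a *hole* is a component of the rest of the tile. For i < ℓ, the *i-th zone* consists of P_i, P_{i+1}, the holes adjacent to both, and the edges among them.

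**(5.4)** *Suppose that Γ fixes 0. Every tile has a linkage with the following properties. Every hole is in a zone. The paths P_0,…,P_ℓ are induced. Every linkage of the subgraph K induced by the paths P_j (j ∈ J) spans K. Each zone can be drawn in a disk with its two paths on the boundary.*

*Proof.* Call {0},…,{ℓ−1} and J *groups*. The paths adjacent to a hole form a clique of B. So a hole either attaches to only one group, or lies in a zone. Choose the linkage with as many vertices in holes of the second kind as possible.

Let K′ consist of the paths of one group and the holes attached only to it. Call a vertex of K′ *exposed* if it is a society vertex or has a neighbor in the tile outside K′. Every linkage of K′ contains every exposed vertex. For society vertices this is because they lie in cuts, and for the others it follows from our choice.

If some linkage of K′ missed a vertex v, then by (5.1) the window S(v) would contain no exposed vertex. It would have at most 2+|Z| or 2w+|Z| neighbors in G, and by (5.3) both numbers are less than t. This proves all but the last statement.

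Consider a zone with paths Q and Q′. They cannot be linked crosswise in the zone, since Γ fixes their indices. Apply (2.1) to their four ends, and let X be one of the deleted sets. As |Z| ≤ t−4, every nonempty subset of X has more than three neighbors in G−Z. Thus X meets one of the paths, say Q.

If X contains no vertex of a hole, it causes no difficulty. Otherwise X meets Q in the interior of a subpath with ends p and p′, and has a third neighbor y. Every hole vertex of X is joined to y by a path avoiding Q.

Add a vertex o adjacent to those vertices of X that are society vertices or have a neighbor in the tile outside the zone. In X∪{p,p′,y,o} there are no disjoint paths from p to p′ and from y to o. Indeed, rerouting Q along the first would free a society vertex, or would give an edge of B from the index of Q′ to an index beyond Q.

Apply (2.1) to p, y, p′, o. Each deleted set is adjacent to o, by connectivity. So its other two neighbors lie on Q, and it contains no hole vertex. It is therefore a subpath of Q. It follows that X can be drawn inside the triangle pp′y with its part of Q on the boundary.

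Hence the zone is planar with the four ends on the boundary. Every hole attaches to both paths, and so lies between them. □

In particular, in a planar stretch the tiles can be drawn inside the disk of the vortex, extending the drawing of G_0′.

**(5.5)** *Every homogeneous stretch contains many consecutive tiles over whose union the sum of κ is bounded below. If the stretch is planar, they can be chosen so that the sum tends to infinity.*

*Proof.* Suppose first that Γ moves 0. For a society vertex x, the vertices strictly between the cuts at its predecessor and successor have at most 2|I|+|Z|+out(x) neighbors. By (5.3), out(x) ≥ 3.

So assume that Γ fixes 0. Take the linkage from (5.4) for the union of all the tiles.

(1) *There are many consecutive tiles in which every vertex off P_ℓ has at most t−6 neighbors in Z, and every vertex of P_ℓ has at most t−5.*

For a non-planar stretch this follows from (5.3). Let the stretch be planar. The second condition fails only boundedly often, by (4.1). Suppose that many tiles contain a vertex v off P_ℓ with t−5 neighbors in Z. We may assume that these neighbors are always the same.

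If v is in a hole, it has two paths, disjoint except for v, to the two paths of its zone. So, whether or not v is in a hole, a constant number of tiles contain a path from P_ℓ through v to P_0. By (5.2) we can extend a constant number of these paths to the first row of the tail.

They are the rungs of a ladder whose rails are P_ℓ and that row. The ladder can be closed through lower rows, contrary to (4.2). This proves (1).

Restrict attention to these tiles. Let n_i be the number of vertices of P_i. For 1 ≤ i ≤ ℓ and v ∈ P_i, let out(v) be the number of edges of zone i−1 at v that are not in P_i. Put out(v) = 0 for the non-society vertices of P_0. Let σ_i be the sum of out(v)−2 over P_i. Then the sum of κ is at least σ_0. Below, O(1) denotes a bounded quantity.

Let i < ℓ, and let zone i have h hole vertices. By Euler's formula it has at most n_i+n_{i+1}+3h edges outside its two paths. By (1) every hole vertex has degree at least 6 in the zone, and every interior vertex v of P_i is incident with at least 4−out(v) of these edges. Summing degrees gives

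σ_i ≥ σ_{i+1} − O(1).

If the stretch is planar, then (1) gives out(v) ≥ 3 for the interior vertices of P_ℓ. So σ_ℓ tends to infinity, as required.

Otherwise w ≥ 3, and t−|Z| ≥ 2w+1 by (5.3). Let K′ = K−V(P_ℓ). Every linkage of K′ spans K′. Fix j ∈ J−{ℓ}, and consider the windows in K′ of the interior vertices of P_j. Each has at most 2(w−1) neighbors in K′, and hence at least three on P_ℓ.

These adjacencies do not cross. That is, there are no v before v′ on P_j and x before x′ on P_ℓ with S(v) adjacent to x′ and S(v′) adjacent to x. For otherwise, take the paths given by (5.1). The one entering from x cannot leave to x′, as the others would then form a linkage of K′ that is not spanning. So we would obtain a linkage that moves ℓ.

Hence the adjacencies form a forest, and there are at most n_j+n_ℓ+O(1) of them. It follows that n_j ≤ n_ℓ/2+O(1). It also follows that at most 3n_ℓ/2+O(1) edges join P_j to the interior of P_ℓ. Summing degrees over the interior of P_ℓ, we obtain

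σ_ℓ + 2n_ℓ ≥ (2w−1)n_ℓ − (w−1)(3n_ℓ/2) − O(1) = (w+1)n_ℓ/2 − O(1).

Since w ≥ 3, the sum σ_ℓ is bounded below, and hence so is σ_0. □

**(5.6)** *The sum of κ over any interval of a society is bounded below.*

*Proof.* Otherwise the sum tends to −∞ on an interval with no exceptional vertex. Since κ ≥ −2, the partial sums reach a new minimum many times. Extract a homogeneous stretch from the cuts at those places. The sum of κ is negative on each of its tiles, contrary to (5.5). □

## 6. EULER'S FORMULA

Let S be obtained from G_0′ by deleting the edges between consecutive society vertices of each vortex, and drawing a cycle through each such society along the boundary of its disk. A vertex of S is *inner* if it is in no vortex. Call the first and last vertex of each society exceptional as well.

An inner vertex is *light* if it has degree five in S, and its faces are disks of length at most six with no exceptional vertex on them. Its *wheel* is the set of vertices on these faces. A light vertex has at least t−5 neighbors in Y.

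**(6.1)** *There are not many light vertices with disjoint wheels.*

*Proof.* Suppose there are. Enlarge each wheel to a set W as follows. For each edge x_{s−1}x_s of a society cycle on its faces, add the vertices of the vortex that lie strictly between the two cuts and can be reached from x_s without using another vertex of these cuts.

The sets W are disjoint and connected in G−Y. By (3.1) and (3.3) we may assume that they have constant size. Apply (3.2). By the remark after (3.3) the sets D_W have constant size, and this constant does not depend on β. So we may assume that they have fewer than β vertices, and that they contain no exceptional vertex.

Suppose that many sets D_W avoid the vortices. By (2.5)(ii) all their cycles are contractible, so their induced embeddings are planar. The large component of G−Y−H−D_W lies in one face of D_W, and this face is not incident with the light vertex. By (3.2)(iii) it is incident with all of T_W. This contradicts (4.3).

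So many sets D_W meet one vortex. Each of them lies inside its outermost concentric cycle or in the vortex itself. The *span* of D_W is the smallest interval of indices containing all the bags that it meets.

Each index s is in boundedly many spans. Indeed, suppose that D_W avoids the cuts next to X_s and meets bags on both sides of it. Then it contains a path of G_0′ between society vertices on both sides of x_s. This path, Y and at most two cuts separate a society interval from the wall. By (3.1), one end of the path is within a bounded number of places of x_s or of an end of the society.

We can therefore find a homogeneous stretch in which every tile contains a span. We may assume that the corresponding light vertices have the same t−5 neighbors in Y. Each is joined to the society by a path of constant length. By (5.3) the stretch is planar.

By (5.4) we can draw its tiles in the disk of the vortex. By (3.2)(ii) we may assume that the distance from each D_W to Z_0 in G−Y−H tends to infinity. So D_W is contained in the enlarged drawing, and lies in a disk. The faces at the light vertex have their boundaries in W.

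All faces of D_W but one contain boundedly many vertices, by (3.1), and hence no neighbor of Z_0. So T_W is again incident with one face, which is not a face at the light vertex. This contradicts (4.3). □

An inner vertex is *regular* if it is not exceptional, has degree six in S, and all its faces are triangles.

**(6.2)** *All but boundedly many vertices of G are regular, and the degrees and face lengths of S are bounded.*

*Proof.* The surface has bounded genus. By Euler's formula,

Σ κ(x) + Σ (deg(v)−6) + 2Σ (|f|−3) ≤ O(1).  (∗)

Here x ranges over the society vertices of the vortices, v over the inner vertices, and f over the faces other than the disks of the vortices. By (5.6) the first sum is bounded below. By (4.1) only boundedly many inner vertices have degree at most four. Only boundedly many faces are not disks.

By (6.1) there is a bounded set Y_1 that meets the wheel of every light vertex and contains the exceptional vertices of S. By (4.1) only boundedly many inner vertices of degree five are in Y_1 or adjacent to it.

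Call a face *rich* if it has length at least seven, or has length at least four and contains a vertex of Y_1. All but boundedly many inner vertices of degree five lie on a rich face. Let each rich face give one unit to each of its vertices that is neither in Y_1 nor adjacent to Y_1. From its term 2(|f|−3) it retains at least max(1, |f|−6).

Now all but boundedly many terms in the last two sums of (∗) are non-negative, and the others are bounded below. So the positive terms have a bounded sum. It follows that all but boundedly many faces are triangles, all but boundedly many inner vertices are regular, and the degrees of inner vertices and the lengths of the faces f are bounded. Also, the sum of κ over each society is bounded.

Suppose that some society has many vertices. By the proof of (5.2), every long interval of it has an inner neighbor. So there is a homogeneous stretch in which each tile is adjacent to its own regular vertex, and these regular vertices have t−6 common neighbors in Y. By (5.3) the stretch is planar.

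By (5.5) the sum of κ tends to infinity on an interval. By (5.6) it is bounded below on the rest of the society, a contradiction. Thus the societies are bounded. By (3.1) so are the vortices, and (∗) bounds the degrees of their society vertices. □

## 7. NEARLY REGULAR TRIANGULATIONS

We need the following consequence of the rooted minor theorem of [15]; see also [5, Section 2.2]. Its hypotheses provide a respectful tangle of unbounded order, whose metric tends to infinity with the distance in the graph.

**(7.1)** *Let T be a sequence of graphs of unbounded order, 2-cell embedded in a fixed surface, with bounded degrees and face lengths. Suppose that every cycle of bounded length bounds a disk with boundedly many vertices. Let L be a fixed graph that can be drawn in the surface, and assign to some of its vertices roots in T whose pairwise distances tend to infinity. Then T has an L minor in which each root lies in its branch set.*

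**Proof of (1.3).** By (6.2), we can delete and add boundedly many vertices and edges to turn S into a simple triangulation T of bounded degree.

If T has a non-contractible cycle of bounded length, cut along it and triangulate the holes. If this disconnects the surface, discard the part that is bounded by (3.1). After boundedly many such steps T satisfies the hypotheses of (7.1).

Let D be the set of vertices of G of unbounded degree; then D ⊆ Y. Call a vertex of T *ordinary* if it has degree six, and its neighbors in T are exactly its neighbors in G−D. All but boundedly many vertices are ordinary, and each has at least t−6 neighbors in D. The other vertices of T form *clusters* of bounded diameter, whose mutual distances tend to infinity.

Fix a vertex in a cluster. For a fixed large r, delete from T the vertices at distance at most r from it, and consider the neighbors of the large component. They form a minimal separator, and so induce a cycle C_r. This cycle bounds a disk containing the cluster, and its vertices are at distance exactly r. Let out(v) count the edges leaving the disk at v ∈ C_r, and let σ be the sum of out(v)−2 over C_r.

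(1) *σ ≥ 0.*

Since all nearby vertices outside the cluster have degree six, Euler's formula shows that σ is the same for all large fixed r. Every vertex of C_{r+1} has a neighbor on C_r, and consecutive vertices of C_r have a common neighbor outside the disk. Hence |C_{r+1}| ≤ |C_r|+σ for all these r. This proves (1).

Choose r_0 large. Let C be a shortest cycle whose closed disk contains that of C_{r_0}. Let C′ = C_R, where R is fixed and much larger. The *annulus* of the cluster lies between C and C′.

By (3.1), if r_0 is large then the annulus is crossed by as many disjoint paths as we like. Together with the cycles C_r, they yield a cylindrical grid with many rings in the middle of the annulus [5, Lemma 2.2]. Choose a set A ⊆ D of size t−6 such that a large number of its rings contain a vertex adjacent to all of A.

(2) *Outside the interior of the annulus, G−A contains neither two disjoint paths from C to C′, nor two disjoint crosses, one with its feet on C and the other with its feet on C′.*

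We first check that any four vertices of C can be linked across the annulus. Otherwise a chord or a path of length two would cut them off, and this would give a shorter cycle than C.

The same holds for C′. It has no chords. A path xyx′ cutting off two vertices of C′ would force y to be at distance R−1 and to have four neighbors on C′. But y also has a neighbor at distance R−2, and the two neighbors of y next to that one are not on C′. This is impossible, as y has degree six.

By Menger's theorem, the ends or feet on each side can therefore be linked to radial paths of the grid. A fixed drawing in a cylinder can be traced in the grid, and its lines can be shifted around the cylinder. So the lines can start at these radial paths, and can pick up A-marks from distinct rings, leaving spare ones. It remains to describe K_6.

For two paths, draw K_4 on 1, 2, 3, 4 in the sphere. In the face 123, put a copy of 5 adjacent to 1, 2, 3, and a copy of 6 adjacent to 5, 1, 3. In the face 124, put a copy of 6 adjacent to 1, 2, 4, and a copy of 5 adjacent to 4 and 6. Joining the two copies of 5, and the two copies of 6, by the given paths yields K_6. Call this plane graph L_0.

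For two crosses, assign the paths of the first cross to branch sets 1 and 2. This gives four lines in the cyclic order 1, 2, 1, 2. Start a line 3 between the second and the third. Replace the third line by 4, and then the fourth by 5. Now every two of 1,…,5 have met, except 3 and 5.

End lines 1 and 2 on a new line 6, which meets 3 and 5. The second cross joins 3 to 5 and 4 to 6. This proves (2).

Let G_1 be obtained from G−D by deleting the vertices of T that lie outside the disks of all the cycles C. A *link* is a path of G_1 between the cycles C of two different clusters, internally disjoint from all these cycles.

(3) *The surface of T is the sphere, and |D| ≤ t−5. If |D| = t−5, there is no link. If |D| = t−6, there are no two disjoint links.*

Choose a set A ⊆ D of size t−6 with many ordinary common neighbors. Contract the disk of each cycle C to a vertex, and apply (7.1). As roots we use far-apart common neighbors of A, for the six branch sets and the spare marks. We also use the contracted vertices; those not otherwise needed are roots of isolated vertices.

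If the surface is not the sphere, take L = K_6. Otherwise take L_0, with pendant vertices added to carry marks. It suffices to have two disjoint connections between four far-apart roots. Every vertex of D−A provides one, and so does every link.

If |D| = t−6, two disjoint links have their ends at four different clusters. For if both had an end at one cluster, they would extend to its cycle C′, contrary to (2). This proves (3).

Consider a cluster, and a vertex z that meets all links from it; if there is no such link, z may be absent. Because the vertices near the cycles C are ordinary, z is on none of them. The *inner society* of the cluster is the component of G_1−z containing C, with the cyclic order of C. The *outer society* consists of C′ and everything else in G−D−z that is outside the annulus and the inner society.

If the outer society is rural, possibly after a vertex has been added to it, then Euler's formula and (1) give

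Σ (6−deg(v)) ≥ 6+σ ≥ 6,  (∗∗)

summed over its vertices not on C′.

Suppose that |D| = t−5. There are no links, and G−D is 5-connected and non-planar. So some inner society is not rural, and by (2.1) it has a cross.

Let A belong to its annulus as in (2), and add the vertex of D−A to the outer society. This vertex has many neighbors there, so all the degrees in (∗∗) are at least six. Hence the enlarged outer society is not rural, and by (2.1) it has a cross. This contradicts (2).

Thus |D| = t−6. The graph G′ = G−D is 6-connected and is not 1-apex. By (2) and Menger's theorem, every cluster has a vertex z as above, or has no link.

(4) *For every choice of z, the inner society is rural, even with z added.*

We first show that the outer society with z added has a cross. If the outer society itself is not rural, this follows from (2.1). If it is rural, then by (∗∗) z has at least six neighbors in it. After adding z all degrees are at least six, so (∗∗) fails and (2.1) applies.

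By (2) the inner society has no cross, and so it is rural. Since G′−z is non-planar, the outer society is not rural, and hence has a cross that avoids z. By (2) again, the inner society with z added has no cross. In (2.1) the only set that can be deleted is {z}, and z can be restored to the drawing. This proves (4).

If some vertex z meets all links, or there is no link, then (4) shows that G′−z or G′ is planar, a contradiction. By (3) there are no two disjoint links. Mader's theorem [10], in the form given in [16], now yields sets X ⊆ X′ with |X| ≤ 3 and the following properties. Every link has an edge within X′. The set X′−X avoids the cycles C and has no neighbor in G_1 outside X′.

Since G′ is 6-connected, X′ = X. Delete from G_1 the at most three edges within X. No vertex meets all links, so the three vertices of X now lie in the components of three different cycles C. Each of them meets all links from its cluster.

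By (4), deleting these edges from G′ leaves a planar graph. Thus G′ has at most 3|V(G′)|−3 edges, although its minimum degree is at least six. This contradiction completes the proof. □
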